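\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\oo}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Fl}{{\mathcal F}l}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
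\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[A Verlinde formula for principal bundles]{A Verlinde formula for principal bundles on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any simple simply connected group. Let $X$ be the projective plane, a Hirzebruch surface, or the blowup of a Hirzebruch surface in points lying on one of two disjoint sections. We determine the dimension of the space of sections of the determinant line bundle $\mu(L)$ on the moduli stack of $G$-bundles on $X$, for every nef $L$ and every second Chern class. The answer is a finite sum, without signs, of products of binomial coefficients attached to the affine Dynkin diagram of $G$. It follows that the generating function is $P(t)/(1-t)^{\chi(L)}$ for an explicit polynomial $P$, with $P(1)=|Z(G)|^{g(L)}$ if $G$ is simply laced and $L$ is big.
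\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $G$ is a simple simply connected complex algebraic group. On a curve, the sections of the determinant line bundles on the moduli stack of $G$-bundles are the conformal blocks. The Verlinde formula gives their dimension for every $G$ and every level. The search for a counterpart on surfaces goes back to Le Potier's strange duality conjecture (see \cite{Da}) and, in physics, to \cite{LMNS}.

For rank $2$ sheaves on rational surfaces, G\"ottsche \cite{Go}, building on \cite{GNY} and \cite{GY}, proved that the generating functions of the Euler characteristics of the determinant bundles are rational. He gave an algorithm for them, carried it out on $\P^2$ up to degree $11$, and made conjectures about their general shape. In this paper we prove a closed formula for the dimensions of the spaces of sections, valid in all degrees and for all groups $G$.

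We consider the following pairs $(X,L)$, with $L$ nef.
\begin{enumerate}
\item $X=\P^2$ and $L=kH$. We put $h(x):=x$.
\item Take a Hirzebruch surface with fibre $F$ and disjoint sections $D_+,D_-$, where $D_+^2=e\in\Z$. Let $X$ be its blowup in a finite, possibly empty, set of points of $D_-$, with exceptional curves $E_j$. We call this the \emph{ruled case}. For $L=kD_++lF-\sum_jc_jE_j$ we put
$$h(x):=l+ex-\sum_j\max(c_j-x,0).$$
\end{enumerate}
All toric del Pezzo surfaces occur in this list. Let $\M^X_G(n)$ be the stack of $G$-bundles on $X$ with $c_2=n$ which are slope semistable in case (1), and trivial on the general fibre in case (2). It carries a determinant line bundle $\mu(L)$, recalled in \S\ref{detbun}.

\begin{Notation}
Let $I=\{0,\ldots,r\}$ be the set of nodes of the untwisted affine Dynkin diagram of $G$. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, $\theta$ the highest root, and $\alpha_0:=-\theta$. We normalize the invariant form by $(\theta,\theta)=2$ and put $d_i:=2/(\alpha_i,\alpha_i)\in\{1,2,3\}$, so that the coroots are $\alpha_i^\vee=d_i\alpha_i$. The positive integers $\kappa_i$ are defined by $\kappa_0=1$ and $\sum_{i\in I}\kappa_i\alpha_i^\vee=0$.
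\end{Notation}

\begin{Definition}\label{config}
A \emph{configuration} of charge $n$ is a family $\bm$ of integers $m_i(x)\ge0$, indexed by $i\in I$ and $x\in[0,k]\cap\frac1{d_i}\Z$, such that
$$\sum_xm_i(x)=n\kappa_i\quad\text{for all }i,\qquad\sum_{i,x}x\,m_i(x)\,\alpha_i^\vee=0.$$
Its \emph{vacancy numbers} are
$$v_i(x):=\delta_{i0}\,h(x)-\sum_{j,y}(\alpha_i^\vee,\alpha_j^\vee)\min(x,y)\,m_j(y).$$
It is \emph{admissible} if $v_i(x)\ge0$ whenever $m_i(x)>0$.
\end{Definition}

\begin{Theorem}\label{main}
For all $G$, all $(X,L)$ as above and all $n\ge0$ we have
$$\dim H^0\big(\M^X_G(n),\mu(L)\big)=\sum_{\bm}\ \prod_{i,x}\binom{v_i(x)+m_i(x)}{m_i(x)},$$
where $\bm$ runs through the admissible configurations of charge $n$.
\end{Theorem}

The right hand side has the shape of the level restricted fermionic sums of the Bethe ansatz \cite{KR}, \cite{HKOTY}, with the finite Dynkin diagram replaced by the affine one. It can be summed over $n$ in closed form (Proposition~\ref{closed}). Write $\chi(L)=L(L-K_X)/2+1$ and $g(L)=L(L+K_X)/2+1$, and let $Z(G)$ be the centre of $G$.

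\begin{Theorem}\label{rat}
There is a polynomial $P^X_{G,L}\in\Z[t]$ such that
$$\sum_{n\ge0}\dim H^0\big(\M^X_G(n),\mu(L)\big)\,t^n=\frac{P^X_{G,L}(t)}{(1-t)^{\chi(L)}}.$$
If $G$ is simply laced and $L^2>0$, then $P^X_{G,L}(1)=|Z(G)|^{g(L)}$.
\end{Theorem}

For $G=SL_2$ these are the denominator and the value $2^{g(L)}$ conjectured in \cite{Go}. In small degrees the polynomials can be found by hand, also for exceptional groups.

\begin{Corollary}\label{cubic}
For $X=\P^2$ and $L=3H$ the polynomial $P^X_{G,L}$ is as follows.
$$\begin{array}{c|c|c|c}
SL_{r+1}&E_6&E_7&E_8\\ \hline
1+t^2+t^3+\ldots+t^{r+1}&1+t^2+t^5&1+t^2&1+t^2-t^6
\end{array}$$
\end{Corollary}

In particular the nonnegativity of the coefficients found in rank $2$ in \cite{Go} fails for $E_8$.

\begin{Remark}
Like the Verlinde formula for curves, Theorem~\ref{main} counts sections on a smooth stack of bundles, so no compactification has to be chosen. It makes no statement about higher cohomology. We do not treat groups which are not simply connected, nor blowups of $\P^2$ in four or more general points. The closest earlier formula that we know of is in rank $1$: Cavey \cite{Ca} counts the sections of ample line bundles on Hilbert schemes of points of Hirzebruch surfaces by lattice points.
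\end{Remark}

{\bf Approach.}
We use no wallcrossing. By \cite{BFG}, bundles on a ruled surface with flags along two sections correspond to maps from $\P^1$ to an affine flag scheme, and the space of these maps has birational coordinates $(w,u)$. In \S\ref{functions} we describe its regular functions in these coordinates. This follows the method of \cite{BDF}, \cite{BFN}, \cite{NW}; for simply laced $G$ it is in substance the description as a Coulomb branch in \cite{BFN}. In \S\ref{sections} we translate the conditions for a function to be a section of $\mu(L)$ into inequalities on exponents and orders of vanishing.

Taking leading terms, in the manner of \cite{FS} and of the monopole formula for instantons on $\C^2$ \cite{CFHM}, gives the inequality $\le$ in Theorem~\ref{main}. The main point is that every possible leading term occurs (\S\ref{dimension}). We first construct explicit functions with the right leading term, modelled on products of minuscule monopole operators \cite{BFN}. They have unwanted poles over one point of $\P^1$, which we can choose. We then combine two such functions and remove the poles with a Frobenius splitting. The same splitting is used for cluster algebras in \cite{BMRS}. The idea that conditions over different points can be met simultaneously was suggested by the valuative independence of theta functions \cite{CMMM}.

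\section{Background material}

\begin{Notation}
\begin{enumerate}
\item $B$ and $B_-$ are opposite Borel subgroups of $G$, $T=B\cap B_-$, and $N$ is the unipotent radical of $B$.
\item The class $c_2$ is normalized by $c_2(\ad\E)=2h^\vee c_2(\E)$, where $h^\vee=\sum_i\kappa_i$.
\item In the ruled case $z$ is the coordinate on the base $\P^1$, and $F_z$ is the fibre over $z$. The singular fibres are $E_j+E_j'$. They lie over distinct points $z_j$, and we assume $z_j\ne0,\infty$.
\item $\eps_i$ is the $i$-th unit vector. The degree of a Borel reduction of a $G$-bundle on $\P^1$ is an element of $\Z^r$. We choose signs so that the reductions of the trivial bundle have degree in $\Z_{\ge0}^r$. A bundle with a reduction of degree $0$ is trivial, and the reduction is then constant.
\end{enumerate}
\end{Notation}

\subsection{Determinant line bundles}\label{detbun}
We use the following standard facts, see \cite{KNR}, \cite{Fa}. The nontrivial bundles in $\Bun_G(\P^1)$ form an irreducible divisor $\Theta$. Its generic point is the bundle of type $\theta^\vee$, induced from $\oo(1)$ by the coroot of a long root. The pullback of $\oo(\Theta)$ to the affine Grassmannian $\Gr_G$ is the ample generator of the Picard group. Under the homomorphism $SL_2\to G$ given by $\alpha_i$, $i\neq 0$, it pulls back to the $d_i$-th power of the ample generator.

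For a smooth rational curve $D\subset X$, let $\Theta_D$ be the pullback of $\Theta$ under restriction to $D$. We put $\mu(kH):=\oo(k\Theta_H)$ on $\P^2$, and in the ruled case
$$\mu(L):=\oo\Big(k\Theta_{D_+}+l\Theta_{F_\infty}-\sum_jc_j\Theta_{E_j}\Big).$$
For vector bundles $\oo(\Theta_D)=\det R\Gamma(D,\E|_D(-1))^{-1}$, so this is the usual determinant bundle.

\begin{Lemma}\label{smooth}
The stack $\M^X_G(n)$ is smooth. Let $D,D'$ be smooth rational curves meeting transversally in one point. Assume that they are lines if $X=\P^2$, and that $(D+D')F\le1$ in the ruled case. Then the restriction $\M^X_G(n)\to\Bun_G(D)\times\Bun_G(D')$ is smooth. In particular $\Theta_D$ is a reduced divisor and $\Theta_D\cap\Theta_{D'}$ has codimension at least $2$.
\end{Lemma}
\begin{proof}
By semistability, respectively by triviality on the general fibre, $\ad\E(K_X+D+D')$ has no sections. By Serre duality $H^2(\ad\E(-D-D'))=H^2(\ad\E)=0$. Hence the stack is smooth, and so is the restriction to $\Bun_G(D\cup D')$. The map from the latter to $\Bun_G(D)\times\Bun_G(D')$ is smooth with fibre $G$.
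\end{proof}

We also use that pullback along the blowup of a point identifies $G$-bundles with the $G$-bundles on the blowup that are trivial on the exceptional curve.

\subsection{Based maps}
Let $s$ be a coordinate on the fibres, with $s=0$ on $D_+$ and $s=\infty$ on $D_-$. Put
$$\widehat N:=\{g\in G[[s]]\mid g(0)\in N\},\qquad\widehat B_-:=\{g\in G[s^{-1}]\mid g(\infty)\in B_-\}.$$
Kashiwara's flag scheme $\Fl=G((s))/\widehat B_-$ classifies $G$-bundles on $\P^1$ with a formal trivialization at $0$ and a $B_-$-reduction at $\infty$. The $\widehat N$-orbit of the base point $o$ is free and open. Its complement is the union of Cartier divisors $\Delta_i$, $i\in I$, cut out by the principal minors of the affine Kac--Moody group. The divisor $\Delta_0$ is the pullback of $\Theta$.

For $i\in I$ let $\varphi_i:SL_2\to G[s^{\pm1}]$ be the homomorphism given by the $i$-th affine simple root. Let $\psi_i^\pm$ be its restrictions to the two unipotent subgroups, and let $\chi_i:\widehat N\to\C$ be the character with $\chi_i(\psi_j^+(c))=\delta_{ij}c$.

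For $\bn=(n_i)\in\Z_{\ge0}^I$ let $Z^{\bn}$ be the scheme of maps $\phi:\P^1\to\Fl$ with $\phi(\infty)=o$ and $\deg\phi^*\Delta_i=n_i$. We write $\phi(z)=\nu(z)\cdot o$, with $\nu$ a rational map to $\widehat N$. The divisors $\phi^*\Delta_i$ define a morphism $\pi:Z^{\bn}\to\A^{(\bn)}:=\prod_i\operatorname{Sym}^{n_i}\A^1$. Put $|\bn|=\sum_i n_i$.

\begin{Theorem}[{\cite[Sections 2, 9, 14, 15 and Appendix]{BFG}}]\label{bfg}\
\begin{enumerate}
\item $Z^{\bn}$ is a smooth irreducible variety of dimension $2|\bn|$.
\item It classifies the $G$-bundles on $\P^1\times\P^1$ with $c_2=n_0$, together with a trivialization along $D_+\cup F_\infty$ and a $B_-$-reduction along $D_-$ which has degree $(n_i-\kappa_in_0)_{i\ge1}$ and is standard at $D_-\cap F_\infty$.
\item \textup{(Factorization.)} Over the pairs of divisors with disjoint supports in $\A^{(\bn)}\times\A^{(\bn')}$, the pullback of $Z^{\bn+\bn'}$ is isomorphic to that of $Z^{\bn}\times Z^{\bn'}$. The isomorphism preserves the germ of $\phi$ at each point of the support, up to left multiplication by regular maps to $\widehat N$.
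\item The fibres of $\pi$ have pure dimension $|\bn|$. The irreducible components of the fibre over $\bn\cdot0$ correspond to the elements of weight $\bn$ in the crystal $B(\infty)$ of the Langlands dual affine algebra.
\end{enumerate}
\end{Theorem}

Part (4) rests on Conjecture 2.27 of \cite{BFG}, which is proved there for affine algebras in Section 15. We need the count of components only for $\bn=\eps_i+\eps_j$ with $i\ne j$. There are two if $i$ and $j$ are adjacent, and one otherwise.

\section{Functions on the space of based maps}\label{functions}

Let $A=\bigsqcup_{i\in I}A_i$ with $|A_i|=n_i$, totally ordered so that $A_0<A_1<\ldots<A_r$. We call $i=i(a)$ the \emph{colour} of $a\in A_i$ and put $\beta_a:=\alpha_{i(a)}^\vee$. Let $\fS$ be the group of permutations of $A$ preserving the colours. Let $w=(w_a)$ be the coordinates on $\A^A$, and let $\widetilde Z^{\bn}$ be the pullback of $Z^{\bn}$ to $\A^A$.

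If $\bn$ is a multiple of $\eps_i$, a based map lies in the line $\varphi_i(SL_2)\cdot o$. So $\nu=\psi_i^+(R/Q)$, where $Q$ is monic of degree $n_i$, and $R$ is prime to $Q$ and of smaller degree. In particular $Z^{\eps_i}=\A^1\times\C^*$. By factorization, for any $\bn$ the part of $\widetilde Z^{\bn}$ where the $w_a$ are distinct is
$$Y=\big\{(w,u)\in\A^A\times(\C^*)^A\bigm|w_a\ne w_b\text{ for }a\ne b\big\},\qquad u_a:=\operatorname{Res}_{z=w_a}\chi_{i(a)}(\nu(z))\,dz.$$
The $u_a$ are compatible with factorization, because the $\chi_i$ are homomorphisms.

\begin{Definition}
For $\la\in\Z^A$ we always write $x_a:=\la_a/d_{i(a)}$. Let $K$ be an algebraically closed field. An element $f=\sum_\la f_\la(w)u^\la\in K(w)[u^{\pm1}]$ is \emph{regular along the diagonals} if it is $\fS$-invariant and satisfies the following.
\begin{itemize}
\item[(D1)] If $a,b$ have different colours, then $\ord_{w_a=w_b}f_\la\ge(\beta_a,\beta_b)\min(x_a,x_b)$ for all $\la$.
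\item[(D2)] If $a\ne b$ have the same colour, then $f$ has no pole along $w_a=w_b$ when the coordinates $u_a,u_b$ are replaced by $\xi:=(w_a-w_b)u_a$ and $\eta:=u_a+u_b$.
\end{itemize}
\end{Definition}

\begin{Proposition}\label{ring}
The regular functions on $Z^{\bn}$ are the $f\in\C(w)[u^{\pm1}]$ which are regular along the diagonals and whose coefficients $f_\la$ have no poles in $\A^A$ outside the diagonals.
\end{Proposition}
\begin{proof}
Since $Z^{\bn}$ is smooth and $\pi$ is equidimensional, we may discard a subset of codimension $2$ in $\A^A$. So we have to determine the divisors of $\widetilde Z^{\bn}$ over the general point of a diagonal $w_a=w_b$. By factorization we may assume $A=\{a,b\}$.

Suppose that the colours agree. Then $\xi=R(w_a)$, and $\eta$ is the coefficient of $z$ in $R$. So $\widetilde Z^{\bn}$ is an open subset of the affine space with coordinates $w_a,w_b,\xi,\eta$, and it meets $w_a=w_b$. This gives (D2).

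Now let $a$ and $b$ have colours $i\ne j$, and put $\rho:=-(\alpha_i,\alpha_j^\vee)\ge0$. For $y_a\in\C^*$ let
$$g_a(z):=\varphi_i\begin{pmatrix}0&y_a\\-y_a^{-1}&z-w_a\end{pmatrix}
=\psi_i^+\Big(\frac{y_a}{z-w_a}\Big)\,\alpha_i^\vee(z-w_a)^{-1}\,\psi_i^-\Big(\frac{-1}{y_a(z-w_a)}\Big),$$
and define $g_b$ likewise. Then $z\mapsto g_b(z)g_a(z)\cdot o$ is a morphism $\A^1\to\Fl$, also when $w_a=w_b$. As $\psi_j^-$ commutes with $\psi_i^+$, it is given by
$$\nu(z)=\psi_j^+\Big(\frac{y_b}{z-w_b}\Big)\,\psi_i^+\Big(\frac{y_a(z-w_b)^{\rho}}{z-w_a}\Big).$$
The torus factor of $g_bg_a$ in the Kac--Moody group is $\alpha_j^\vee(z-w_b)^{-1}\alpha_i^\vee(z-w_a)^{-1}$. So $\Delta_i$ and $\Delta_j$ pull back to $[w_a]$ and $[w_b]$, and the other $\Delta$'s pull back to $0$. Since $\widehat N$ is prounipotent, partial fractions give a unique factorization $\nu=\nu_1\nu_2$, also in families, with $\nu_1$ regular on $\A^1$ and $\nu_2(\infty)=1$. Multiplying by $\nu_1^{-1}$ we obtain a morphism $\A^2\times(\C^*)^2\to Z^{\bn}$ with
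\begin{equation}\label{chart}
u_a=y_a(w_a-w_b)^{\rho},\qquad u_b=y_b.
\end{equation}

We claim that it is an open immersion. It is an isomorphism over $w_a\ne w_b$, so by Zariski's main theorem it suffices to show that the fibres over $w_a=w_b$ are finite. The morphism is equivariant for $T\times\C^*$, where $\C^*$ rotates $s$. Let $T'$ be the identity component of the kernel of the $j$-th affine simple root. It fixes $w_a,w_b,y_b$, which are determined by the based map, and it acts transitively on the values of $y_a$. So an infinite fibre would give a $T'$-invariant based map. Such a map lies in $\varphi_j(SL_2)\cdot o$, which contradicts $n_i=1$. This proves the claim.

Thus $w_a=w_b$ in this chart is a divisor of $Z^{\bn}$. By \eqref{chart}, $f$ is regular along it if and only if $\ord_{w_a=w_b}f_\la\ge-\rho\la_a=(\beta_a,\beta_b)x_a$ for all $\la$. Exchanging $a$ and $b$ gives the condition with $x_b$ in place of $x_a$, and it gives a different divisor if $\rho>0$. By Theorem~\ref{bfg}(4) there are no further divisors. As $(\beta_a,\beta_b)\le0$, the two conditions together are (D1).
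\end{proof}

\section{Sections of the determinant line bundles}\label{sections}

For $n=0$ the trivial bundle is open and dense in $\M^X_G(0)$, and both sides of Theorem~\ref{main} are $1$. From now on let $n\ge1$ and $n_i:=n\kappa_i$, so that $\sum_a\beta_a=0$. For $X=\P^2$ we put $e=1$ and $l=0$.

Consider the following conditions on $f=\sum f_\la u^\la$. They are imposed for all $\la$ with $f_\la\ne0$.
\begin{itemize}
\item[(S0)] $f$ is regular along the diagonals, and $f_\la$ has no poles in $\A^A$ outside the diagonals.
\item[(S1)] $\deg_{w_a}f_\la\le\delta_{i(a),0}\,(l+e\la_a)-2\la_a$ for all $a$.
\item[(S2)] $\ord_{w_a=z_j}f_\la\ge\max(c_j-\la_a,0)$ for all $a\in A_0$ and all $j$.
\item[(S3)] $\sum_ax_a\beta_a=0$.
\item[(S4)] $x_a\le k$ for all $a\notin A_0$.
\item[(S5)] $x_a\ge0$ for all $a\notin A_0$.
\end{itemize}

\begin{Theorem}\label{model}
In the ruled case $H^0(\M^X_G(n),\mu(L))$ is the space of $f\in\C(w)[u^{\pm1}]$ satisfying \textup{(S0)--(S5)}. For $X=\P^2$ it is the space of $f$ satisfying \textup{(S0)--(S4)}.
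\end{Theorem}

Until \S\ref{blow} let $X$ be a Hirzebruch surface, and write $\M=\M^X_G(n)$. Let $\M'\subset\M$ be the complement of $\Theta_{D_+}\cup\Theta_{D_-}$, and let $\U_z\subset\M'$ be the complement of $\Theta_{F_z}$. These are dense by Lemma~\ref{smooth}.

\subsection{Poles along a fibre}
A \emph{triple} $(\E,b_+,b_-)$ is a bundle in $\M$ with a $B$-reduction on $D_+$ and a $B_-$-reduction on $D_-$. It is \emph{good at $z$} if $\E|_{F_z}$ is trivial and the two flags which it receives are opposite.

Let $\PP$ be the stack of triples of degrees $(0,0)$, together with a reduction of $b_+$ to $N$. It is a bundle over $\M'$ with fibre $G/N\times G/B_-$. Let $\PP_z\subset\PP$ be the open substack of triples which are good at $z$. Over the points of the base where a triple is good, the $N$-reduction and $b_-$ trivialize $\E$ canonically. So on $\PP_\infty$ the bundle is trivialized along $F_\infty$, and hence along $D_+$. After elementary transformations centred at $F_\infty\cap D_\pm$, Theorem~\ref{bfg}(2) gives
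$$\PP_\infty=Z^{\bn}.$$
In the same way $\PP_z\cong Z^{\bn}$ for every $z$. In particular the $\U_z$ and $\M$ are irreducible.

\begin{Lemma}\label{vertical}
$H^0(\M',\oo(l\Theta_{F_\infty}))$ is the space of $f$ satisfying \textup{(S0), (S1), (S3)}.
\end{Lemma}
\begin{proof}
Sections on $\M'$ are the $T$-invariant sections on $\PP$. The torus scales $u_a$ by $\alpha_{i(a)}$, so $T$-invariance is (S3).

We show that the complement of $\bigcup_z\PP_z$ has codimension at least $2$. The $\U_z$ with $z\in\A^1$ cover $\M'$. Over $\U_z$ the complement of $\PP_z$ consists of $r$ irreducible divisors, one for each relative position of codimension one of the two flags. The $i$-th of them meets $\PP_\infty$: take a point of $Y$ with $w_a=z$ for some $a\in A_i$. This gives the assertion.

Regularity on $\PP_\infty$ is (S0), by Proposition~\ref{ring}. Let $z_0\in\A^1$. Over $\P^1\setminus\{z_0\}$ we use the coordinates $z'=1/(z-z_0)$ and $s'=(z-z_0)^{-e}s$. They give coordinates $(w',u')$ on $\PP_{z_0}$. The residues can be computed from any local formal trivialization along $D_+$ which is compatible with the $N$-reduction. Moreover $\chi_0$ is a coefficient of $s$, while the other $\chi_i$ are coefficients of $s^0$. Therefore
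$$w_a'=\frac1{w_a-z_0},\qquad u_a'=-(w_a-z_0)^{e\delta_{i(a),0}-2}\,u_a.$$
On $\PP_{z_0}$ the divisor $\Theta_{F_\infty}$ has the equation $\prod_{a\in A_0}w'_a$. The complement of $\PP_\infty$ in $\PP_{z_0}$ is given by $\prod_{a\in A}w_a'=0$. As $\pi$ is equidimensional, each of its components meets the locus where the $w_a'$ are distinct. So the remaining condition is that the coefficients of $f\prod_{a\in A_0}w_a'^{\,l}$ with respect to $u'$ have no poles along $w'_b=0$, for any $b$. This is (S1).
\end{proof}

\subsection{Poles along the two sections}

\begin{Lemma}\label{irred}
The divisors $\Theta_{D_+}$ and $\Theta_{D_-}$ are irreducible and distinct.
\end{Lemma}
\begin{proof}
We first show that all fibres of $\M\setminus\Theta_{F_\infty}\to\Bun_G(D_+)$ are isomorphic. Let $\E_+,\E_+'$ be bundles on $D_+=\P^1$, and fix an isomorphism between them over $\A^1$. A bundle $\E$ in the fibre over $\E_+$ is canonically the pullback of $\E_+$ near $F_\infty$. Replace it there by the pullback of $\E_+'$. This is invertible and works in families. It preserves $c_2$, which is the degree of the divisor of jumping fibres.

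The fibre over the trivial bundle is a $G$-torsor over an open substack of $\M$, so it is irreducible. Hence the fibre over the bundle of type $\theta^\vee$ is irreducible. Its image is dense in $\Theta_{D_+}$ by Lemma~\ref{smooth}. The same argument applies to $D_-$.

For $i\ne0$, a point of $Z^{\bn-\eps_i}$ gives a bundle which is trivial on $D_+$. On $D_-$ it has a reduction of degree $-\eps_i$, so it is not trivial there.
\end{proof}

\begin{Lemma}\label{horizontal}
Let $f\in H^0(\M',\oo(l\Theta_{F_\infty}))$. Then $f$ has a pole of order at most $k$ along $\Theta_{D_+}$ if and only if \textup{(S4)} holds. It is regular along $\Theta_{D_-}$ if and only if \textup{(S5)} holds.
\end{Lemma}
\begin{proof}
Fix $a$ of colour $i\ne0$. Let $\overline Y\supset Y$ be obtained by letting $u_a$ range over $\P^1$. We extend the dominant map $Y\to\M$ to $\overline Y$.

The coordinates other than $w_a,u_a$ give a point of $Z^{\bn-\eps_i}$. This is a triple of degrees $(0,-\eps_i)$, good at $w_a$ and at $\infty$. Its bundle is canonically trivial near $F_{w_a}$, so we can modify it along this fibre by any point of $\Gr_G=G((\zeta))/G[[\zeta]]$, where $\zeta=z-w_a$. By factorization, the point $(w,u)$ of $Y$ is the modification by
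\begin{equation}\label{hecke}
\psi_i^+(-u_a/\zeta)\,G[[\zeta]]=\psi_i^-(-\zeta/u_a)\,\alpha_i^\vee(\zeta)^{-1}G[[\zeta]].
\end{equation}
The left hand side is defined for $u_a\ne\infty$ and the right hand side for $u_a\ne0$. This gives the extension, and its image does not meet $\Theta_{F_\infty}$.

By \eqref{hecke} the degree of $b_+$ is constant, hence $0$, for $u_a\ne\infty$. Likewise the degree of $b_-$ is $0$ for $u_a\ne0$. So the preimage of $\Theta_{D_+}$ is contained in $\{u_a=\infty\}$, and that of $\Theta_{D_-}$ in $\{u_a=0\}$. The curve \eqref{hecke} is the image under $\varphi_i$ of a line in $\Gr_{SL_2}$, so $\oo(\Theta)$ has degree $d_i$ on it. Therefore
$$\Theta_{D_+}|_{\overline Y}=d_i\{u_a=\infty\},\qquad\Theta_{D_-}|_{\overline Y}=d_i\{u_a=0\}.$$
This proves that (S4) and (S5) are necessary.

For the converse choose $i$ with $\alpha_i$ long, so that $d_i=1$. It is enough to show that $\{u_a=0\}$ dominates $\Theta_{D_-}$ and that $\{u_a=\infty\}$ dominates $\Theta_{D_+}$. By Lemmas~\ref{smooth} and~\ref{irred}, a general $\E\in\Theta_{D_-}$ is trivial on $D_+$ and $F_\infty$, and of type $\theta^\vee$ on $D_-$. As $\theta^\vee$ is conjugate to $\pm\alpha_i^\vee$, there is a reduction $b_-$ of degree $-\eps_i$. Choose a constant $b_+$ opposite to it at $\infty$. We see that $\E$ comes from $Z^{\bn-\eps_i}$. This variety is irreducible, so $\{u_a=0\}$ dominates $\Theta_{D_-}$.

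In the same way a general $\E\in\Theta_{D_+}$ underlies a triple of degrees $(-\eps_i,0)$ which is good at $\infty$, and hence at a general $w_a$. Among triples good at $w_a$ and $\infty$, the modification by $\alpha_i^\vee(\zeta)^{-1}$ is a bijection from those of degrees $(0,-\eps_i)$ to those of degrees $(-\eps_i,0)$. So $\E$ arises by this modification from a point of an open subset of the irreducible variety $Z^{\bn-\eps_i}\times\A^1$. Hence $\{u_a=\infty\}$ dominates $\Theta_{D_+}$.
\end{proof}

\subsection{Blowups and the plane}\label{blow}

\begin{proof}[Proof of Theorem~\ref{model}]
For Hirzebruch surfaces the theorem follows from Lemmas~\ref{vertical} and~\ref{horizontal}.

Now let $X$ be a blowup. For a set $J$ of indices, let $X_J$ be obtained by contracting $E_j'$ for $j\in J$ and $E_j$ for $j\notin J$. It is a Hirzebruch surface with $D_+^2=e+|J|$. The $\M^{X_J}_G(n)$ are dense open substacks of $\M^X_G(n)$. By Lemma~\ref{smooth} for $E_j,E_j'$, the complement of their union has codimension at least $2$.

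Use the coordinates $(w,u)$ of $X_\emptyset$. For $j\in J$ the divisor $\Theta_{E_j}$ restricts on $\M^{X_J}_G(n)$ to $\Theta_{F_{z_j}}$. The function $\prod_{a\in A_0}(w_a-z_j)$ has divisor $\Theta_{F_{z_j}}-\Theta_{F_\infty}$ there. So $f$ is a section of $\mu(L)$ over $\M^{X_J}_G(n)$ if and only if $f\prod_{j\in J,\,a\in A_0}(w_a-z_j)^{-c_j}$ is a section of $\mu\big(kD_++(l-\sum_{j\in J}c_j)F\big)$.

The fibre coordinate of $X_J$ is $s\prod_{j\in J}(z-z_j)$. So its coordinates are $u_a/\prod_{j\in J}(w_a-z_j)$ for $a\in A_0$, and $u_a$ for $a\notin A_0$. Apply the theorem to $X_J$. Along $w_a=z_j$, with $a\in A_0$, it requires $\ord f_\la\ge c_j-\la_a$ if $j\in J$, and $\ord f_\la\ge0$ if $j\notin J$. The other conditions do not depend on $J$. Letting $J$ vary gives (S2).

Finally let $X=\P^2$. Let $\widehat X$ be its blowup in a point, with $D_-$ the exceptional curve and $D_+$ a line. A bundle on $\P^2$ which is trivial on a line is semistable. So $\M^{\widehat X}_G(n)\setminus\Theta_{D_-}$ is an open substack of $\M^{\P^2}_G(n)$. Its complement has codimension at least $2$, by Lemma~\ref{smooth} for two lines through the point. We conclude by Lemmas~\ref{vertical} and~\ref{horizontal}.
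\end{proof}

\section{The dimension formula}\label{dimension}

We now work over an algebraically closed field $K$, with distinct $z_j\in K^*$. As $L$ is nef, $0\le c_j\le k$.

\subsection{Leading terms}
Order $\Z^A$ lexicographically. The \emph{leading term} of $f\ne0$ is the nonzero term $f_\la u^\la$ with the largest $\la$. If $f$ is $\fS$-invariant, this $\la$ is \emph{sorted}, that is, nonincreasing on each $A_i$. For $\la\in\Z^A$ and $x\in\R$ put
\begin{gather*}
\gamma(x):=-\sum_b\min(x,x_b)\beta_b,\qquad v_i(x):=\delta_{i0}h(x)+(\alpha_i^\vee,\gamma(x)),\\
e_\la:=\prod_{a<b}(w_a-w_b)^{(\beta_a,\beta_b)\min(x_a,x_b)}\prod_{a\in A_0}\prod_j(w_a-z_j)^{\max(c_j-\la_a,0)}.
\end{gather*}
The exponents are integers. If $a$ and $b$ have the same colour, the exponent is $2\min(\la_a,\la_b)$. So $e_\la$ is invariant under the stabilizer $\fS_\la$. Let $\Gamma_\la$ be the space of $\fS_\la$-invariant polynomials $g\in K[w]$ with $\deg_{w_a}g\le v_{i(a)}(x_a)$ for all $a$.

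The sorted $\la$ which satisfy (S3) and $0\le x_a\le k$ for all $a$ are the same as the configurations of charge $n$, by $m_i(x)=\#\{a\in A_i\mid x_a=x\}$. The $v_i(x)$ are then the vacancy numbers. We have $\Gamma_\la=0$ unless the configuration is admissible, and in that case
\begin{equation}\label{dimG}
\dim\Gamma_\la=\prod_{i,x}\binom{v_i(x)+m_i(x)}{m_i(x)}.
\end{equation}

\begin{Lemma}\label{lead}
If $f\neq0$ satisfies \textup{(S0)--(S2)}, its leading term is $ge_\la u^\la$ with $g\in\Gamma_\la$.
\end{Lemma}
\begin{proof}
Let $a<b$ have the same colour. Let $f'$ be the part of $f$ which has degree $\la_a+\la_b$ in $u_a,u_b$ and degree $\la_c$ in each other $u_c$. Condition (D2) is homogeneous for these gradings, so it holds for $f'$. Also $f'$ is invariant under the transposition $(ab)$. So the exponents of $u_a$ and $u_b$ in $f'$ lie between $\la_b$ and $\la_a$. The function
\begin{equation}\label{unit}
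(w_a-w_b)^2u_au_b=\xi\big((w_a-w_b)\eta-\xi\big)
\end{equation}
has order $0$ along $w_a=w_b$. Divide $f'$ by its $\la_b$-th power. The result is a polynomial in $\xi,\eta$ whose coefficients are regular along $w_a=w_b$. Putting $\xi=0$ and applying $(ab)$, we find that $f_\la/(w_a-w_b)^{2\la_b}$ is regular along $w_a=w_b$.

Together with (D1) and (S2) this shows that $g=f_\la/e_\la$ is a polynomial. It is $\fS_\la$-invariant. We have
$$\deg_{w_a}e_\la=-(\beta_a,\gamma(x_a))-2\la_a+\delta_{i(a),0}\sum_j\max(c_j-\la_a,0),$$
so (S1) for $f_\la$ is equivalent to $\deg_{w_a}g\le v_{i(a)}(x_a)$.
\end{proof}

The function $h$ is concave, and $(\alpha_i^\vee,\alpha_j^\vee)\le0$ for $i\ne j$. Therefore
\begin{equation}\label{concave}
v_i\text{ is concave on each interval with no $x_a$, $a\in A_i$, in its interior.}
\end{equation}

\begin{Lemma}\label{range}
Assume that $\la$ satisfies \textup{(S3)} and that $\Gamma_\la\ne0$. Then the minimum and the maximum of the $x_a$ are attained outside $A_0$. If $h(x)=x$, then all $x_a$ are nonnegative.
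\end{Lemma}
\begin{proof}
By $\sum_b\beta_b=0$ and (S3) we have
$$\gamma(x)=\sum_b\max(x-x_b,0)\beta_b=\sum_b\max(x_b-x,0)\beta_b.$$
For $i\ne0$ the function $v_i$ vanishes for large $|x|$ and is nonnegative at the $x_a$ with $a\in A_i$. By \eqref{concave} it is nonnegative everywhere. So $\gamma(x)$ is dominant for all $x$. If the minimum or the maximum were attained only on $A_0$, then at nearby points $\gamma(x)$ would be a positive multiple of $-\theta$, which is not dominant.

Let $h(x)=x$. Let $x'$ be the minimum of all $x_a$, and $x''$ the minimum over $A_0$. Then $v_0(x')=x'$ and $v_0(x'')\ge0$, so we may assume $x'<x''$. The slope $\sigma$ of $\gamma$ immediately to the right of $x'$ is then a nonzero dominant element of the coroot lattice. So the slope of $v_0$ there is $1-(\theta,\sigma)\le0$. By \eqref{concave} we get $x'=v_0(x')\ge v_0(x'')\ge0$.
\end{proof}

By Theorem~\ref{model} and these two lemmas, the leading exponent of a nonzero section of $\mu(L)$ is an admissible configuration. Filtering by leading terms we obtain
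\begin{equation}\label{upper}
\dim H^0(\M^X_G(n),\mu(L))\le\sum_{\la\text{ admissible}}\dim\Gamma_\la.
\end{equation}

\subsection{Functions with given leading term}

\begin{Definition}
For $\sigma,\tau\in\Z_{\ge0}$ let $V(\sigma,\tau)$ be the space of $f\in K(w)[u]$ defined by (S0)--(S3) and by $0\le x_a\le k$ for all $a\in A$, with two changes. The $f_\la$ may have poles of order at most $\sigma$ along each $w_a=0$, and the bounds in (S1) are raised by $\tau$.
\end{Definition}

Fix an admissible configuration $\la$ and $0\ne g\in\Gamma_\la$. A \emph{lift} of $g$ is an element with leading term $ge_\la u^\la$.

\begin{Lemma}\label{lift}
For $\tau$ sufficiently large, $g$ has a lift in $V(0,\tau)$ and a lift in $V(\tau,0)$.
\end{Lemma}
\begin{proof}
If $k=0$ take $f=g$. Let $k>0$. A \emph{layer} is a pair $\omega=(i,q)$ with $1\le q\le d_ik$. To it we attach the interval $J_\omega=(\frac{q-1}{d_i},\frac q{d_i}]$ and the initial segment $S^0_\omega=\{a\in A_i\mid\la_a\ge q\}$ of $A_i$.

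Consider products $\prod_\omega g_\omega$, where $g_\omega$ is a polynomial in the $w_a$, $a\in A_i$, invariant under the stabilizer of $S_\omega^0$. They span a ring. It contains the coefficients of the monic polynomials $\prod_{a\in S^0_\omega}(z-w_a)$ and $\prod_{a\in A_i}(z-w_a)$, hence also those of their successive quotients. So it is the ring of all $\fS_\la$-invariant polynomials. As degrees do not matter for the first assertion, we may assume $g=\prod_\omega g_\omega$.

For $S\subset A_i$ with $|S|=|S_\omega^0|$, let $g_\omega(S)$ be the corresponding permutation of $g_\omega$, and put
$$M_\omega(S):=g_\omega(S)\prod_{a<b\text{ in }S}(w_a-w_b)^2\prod_{a\in S}u_a.$$
If $\omega=(0,q)$, we include in $M_\omega(S)$ the further factor $\prod_{a\in A_0\setminus S}\prod_{j:\,c_j\ge q}(w_a-z_j)$. Define
$$f:=\sum_{(S_\omega)}\ \prod_\omega M_\omega(S_\omega)\prod_{\substack{\omega=(i,q),\ \omega'=(i',q')\\ i<i'}}\ \prod_{a\in S_\omega,\,b\in S_{\omega'}}(w_a-w_b)^{(\alpha_i^\vee,\alpha_{i'}^\vee)\,|J_\omega\cap J_{\omega'}|},$$
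where the sum is over all choices of such subsets $S_\omega$. The exponents are integers, because $(\alpha_i^\vee,\alpha_{i'}^\vee)$ is divisible by $d_i$ and by $d_{i'}$. The element $f$ is $\fS$-invariant. Its leading term is the summand with $S_\omega=S^0_\omega$ for all $\omega$, which is $ge_\la u^\la$.

Consider any summand, with exponent $\la'$. Let $J_a\subset(0,k]$ be the union of the $J_\omega$ with $a\in S_\omega$. It has length $x'_a$. For $a,b$ of different colours, the order along $w_a=w_b$ is
$$(\beta_a,\beta_b)\,|J_a\cap J_b|\ge(\beta_a,\beta_b)\min(x_a',x_b').$$
This is (D1). For $a\in A_0$ the order along $w_a=z_j$ is at least the length of $(0,c_j]\setminus J_a$, which gives (S2). The sums of $\la'$ and of $\la$ over each $A_i$ agree, which gives (S3).

To check (D2) for $a,b\in A_i$, fix the $S_{\omega'}$ of all other colours. Up to a factor not involving the colour $i$, the remaining sum is a product, over the layers $\omega$ of colour $i$, of sums $\sum_SH(S)M_\omega(S)$. Here $H(S)$ is regular along $w_a=w_b$, and $(ab)$ permutes the terms as it permutes the sets $S$. Terms in which $S$ contains both or neither of $a,b$ are regular, by \eqref{unit}. The others come in pairs
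$$u_aH_1+u_bH_2=\eta H_2+\xi\,\frac{H_1-H_2}{w_a-w_b},$$
where $H_1,H_2$ are regular along $w_a=w_b$, free of $u_a,u_b$, and exchanged by $(ab)$. These are regular too. Hence $f\in V(0,\tau)$ for large $\tau$.

For the second assertion put
$$w_a'=w_a^{-1},\qquad u_a'=w_a^{e\delta_{i(a),0}-2}u_a,\qquad f(w,u)=f'(w',u')\prod_{a\in A_0}w_a^{\,l}.$$
This identifies $V(\sigma,\tau)$ with the space $V(\tau,\sigma)$ for the points $z_j^{-1}$. Only (D2) needs a comment: the new $\xi,\eta$ are obtained from the old ones by a triangular linear transformation which is regular and invertible along $w_a=w_b$. The leading coefficient $ge_\la$ corresponds to a nonzero constant times $g'e'_\la$, where $g'=g(1/w')\prod_a(w_a')^{v_{i(a)}(x_a)}$. This is a polynomial, because $g\in\Gamma_\la$. Now apply the first assertion to $g'$.
\end{proof}

\subsection{Removing the poles}

\begin{Proposition}\label{frob}
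If $K$ has characteristic $p>2$, then $g$ has a lift in $V(0,0)$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{lift} there is a lift in $V(\sigma,\tau)$ whenever $\sigma+\tau$ is large. By descending induction on $\sigma+\tau$ it suffices to show the following: if there are lifts $f_1\in V(\sigma+1,\tau)$ and $f_2\in V(\sigma,\tau+1)$, then there is one in $V(\sigma,\tau)$.

Let $\Phi$ be the standard Frobenius splitting of $K(w,u)$. It is additive and satisfies $\Phi(H_1^pH_2)=H_1\Phi(H_2)$. It sends a monomial to its $p$-th root if all exponents are divisible by $p$, and to $0$ otherwise. It commutes with $\fS$. Writing $H\in K(w)$ as a polynomial divided by a $p$-th power, one sees the following.
\begin{itemize}
\item[(a)] If $H$ has order at least $pc$ along a prime divisor of $\A^A$, with $c\in\Z$, then $\Phi(H)$ has order at least $c$.
\item[(b)] $\ord_{w_a=0}\Phi(H)\ge\frac1p\ord_{w_a=0}H$, and $\deg_{w_a}\Phi(H)\le\frac1p\deg_{w_a}H$.
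\end{itemize}
We put
$$\widetilde f:=f_1^{\,p-1}f_2,\qquad f:=\Phi(\widetilde f),$$
so that $f_{\la'}=\Phi(\widetilde f_{p\la'})$ for all $\la'$. The leading term of $\widetilde f$ is $(ge_\la u^\la)^p$. So $f$ is an $\fS$-invariant lift of $g$. We show that $f\in V(\sigma,\tau)$.

The coefficient $\widetilde f_{p\la'}$ is a sum of products of $p$ coefficients of $f_1$ and $f_2$, whose exponents have average $\la'$. So the conditions on the exponents pass to $f$. The lower bounds in (D1) and (S2) are convex integer valued functions of the exponent. So these conditions pass to $f$ by (a), and by (a) no new polar divisors appear. Along $w_a=0$ the pole of $\widetilde f_{p\la'}$ has order at most $p\sigma+p-1$. Its degree in $w_a$ exceeds $p$ times the bound (S1) for $\la'$ by at most $p\tau+1$. By (b), and because orders are integers, $f_{\la'}$ has a pole of order at most $\sigma$ and exceeds the bound (S1) by at most $\tau$.

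It remains to check (D2). Let $\Omega=\bigwedge_c\frac{dw_c}{w_c}\wedge\frac{du_c}{u_c}$. Then $f\Omega$ is the image of $\widetilde f\,\Omega$ under the Cartier operator. This operator does not depend on coordinates and preserves regular top forms \cite[\S1.3]{BK}. In the coordinates of (D2), the form $\Omega$ has a simple zero along $w_a=w_b$, by \eqref{unit}. As $\widetilde f$ is regular there, $f$ has at most a simple pole. The transposition $(ab)$ fixes $\eta$ and sends $\xi$ to $\xi-(w_a-w_b)\eta$. So it fixes the divisor $w_a=w_b$ pointwise and changes the sign of its equation. Since $p\ne2$, the invariant function $f$ cannot have a simple pole along it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f\in V(0,0)$. By (D2), $f$ is a polynomial in $\xi,\eta$ with regular coefficients, so the $f_\la$ have no poles along the diagonals of equal colour. Along the other diagonals the poles are bounded by (D1). The degrees are bounded by (S1), and only finitely many $\la$ are allowed. Clearing denominators, we see that $V(0,0)$ is the solution space of a finite system of linear equations. The system is the same for all $K$, and its coefficients are integer polynomials in the $z_j$.

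Now take $K=\C$ and choose a nonzero minor of the system of maximal size. Adjoin to $\Z[z_j]\subset\C$ the inverses of this minor, of $2$, of the $z_j$ and of their differences. The resulting ring is finitely generated, so it maps to a finite field. The characteristic is odd and the rank of the system is unchanged. By Proposition~\ref{frob} we therefore have, over $\C$,
$$\dim V(0,0)\ge\sum_{\la\text{ admissible}}\dim\Gamma_\la.$$
By Theorem~\ref{model}, $V(0,0)\subset H^0(\M^X_G(n),\mu(L))$. So \eqref{upper} is an equality, and the theorem follows from \eqref{dimG}.
\end{proof}

\section{The generating functions}

\subsection{Rationality}
A configuration defines the path $\gamma(x)=-\sum_{j,y}\min(x,y)m_j(y)\alpha_j^\vee$. It is piecewise linear and vanishes outside $(0,k)$, and its slope jumps at $x$ by $\sum_im_i(x)\alpha_i^\vee$. Since $L$ is nef, $h(0)\ge0$ and $h(k)\ge0$. So by \eqref{concave} the configuration is admissible if and only if all $v_i$ are nonnegative on $[0,k]$, that is, if and only if
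\begin{equation}\label{alcove}
\gamma(x)\text{ is dominant and }(\theta,\gamma(x))\le h(x)\quad\text{for all }x\in[0,k].
\end{equation}
The slopes lie in the coroot lattice and the breaks in $\frac16\Z$, so there are only finitely many such paths.

At an integer $x$ we may add $(\kappa_i)_i$ to $(m_i(x))_i$. This raises the charge by one and does not change $\gamma$. We call a configuration \emph{reduced} if it does not arise in this way from another one. The only relations among the $\alpha_i^\vee$ are the multiples of $\sum\kappa_i\alpha_i^\vee=0$, and the colour $0$ occurs only at integers. So a reduced configuration is determined by its path. Theorem~\ref{main} now gives the following.

\begin{Proposition}\label{closed}
The series $\sum_n\dim H^0(\M^X_G(n),\mu(L))\,t^n$ equals the finite sum
$$\sum_{\bm}t^{n(\bm)}\prod_{i,\;x\notin\Z}\binom{v_i(x)+m_i(x)}{v_i(x)}\prod_{x=0}^k\Bigg(\sum_{q\ge0}t^q\prod_{i\in I}\binom{v_i(x)+m_i(x)+q\kappa_i}{v_i(x)}\Bigg)$$
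over the reduced admissible configurations $\bm$, where $n(\bm)$ is the charge.
\end{Proposition}

If $G$ is simply laced, the paths are arbitrary sequences $\gamma(1),\ldots,\gamma(k-1)$ in the root lattice satisfying \eqref{alcove}. The formula then reads
\begin{equation}\label{ade}
\sum_\gamma\ \prod_{x=0}^k\ \sum_{(m_i)}t^{m_0}\prod_{i\in I}\binom{v_i(x)+m_i}{m_i}.
\end{equation}
The inner sum is over the $(m_i)\in\Z_{\ge0}^I$ with $\sum_im_i\alpha_i=\gamma(x-1)-2\gamma(x)+\gamma(x+1)$.

\begin{proof}[Proof of Theorem~\ref{rat}]
By Riemann--Roch, $\chi(L)=\sum_{x=0}^k(h(x)+1)$, and for $k\ge1$ also $g(L)=\sum_{x=1}^{k-1}(h(x)-1)$. Consider the factor belonging to an integer $x$ in Proposition~\ref{closed}. The coefficient of $t^q$ is an integer valued polynomial in $q$ of degree
$$\sum_iv_i(x)\le\sum_i\kappa_iv_i(x)=h(x).$$
So $(1-t)^{h(x)+1}$ times this factor lies in $\Z[t]$. This proves the first statement.

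The value of that polynomial at $t=1$ is $0$ unless $v_i(x)=0$ for all $i$ with $\kappa_i>1$. In the remaining case it is the multinomial coefficient $h(x)!/\prod_iv_i(x)!$. For $x=0$ and $x=k$ the value is $1$.

Now let $G$ be simply laced and $L^2>0$. Then $k\ge1$, and $h(x)\ge1$ for the integers $0<x<k$. Let $\varpi_i$ be the fundamental weights and $\varpi_0=0$, so that $\gamma(x)=\sum_iv_i(x)\varpi_i$. The $\varpi_i$ with $\kappa_i=1$ are a system of representatives for the weight lattice modulo the root lattice, a group of order $|Z(G)|$. So the sum of the multinomial coefficients over all choices of $\gamma(x)$ counts the $h(x)$-tuples in this group with sum zero. There are $|Z(G)|^{h(x)-1}$ of them. The $\gamma(x)$ are chosen independently, so $P^X_{G,L}(1)=|Z(G)|^{g(L)}$.
\end{proof}

\subsection{Explicit computations on the plane}
Let $X=\P^2$ and let $G$ be simply laced. Then \eqref{alcove} forces $\gamma(1)=0$. So $P^X_{G,L}=1$ for $k\le2$.

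\begin{proof}[Proof of Corollary~\ref{cubic}]
A path is given by one dominant element $\gamma=\gamma(2)$ of the root lattice with $(\theta,\gamma)\le2$. The factors of \eqref{ade} for $x=0,1,3$ are $(1-t)^{-x-1}$. So $\gamma$ contributes to $P^X_{G,L}$ the factor for $x=2$, multiplied by $(1-t)^3$. In this factor $m_i=\kappa_im_0-2\gamma_i$, where $\gamma=\sum_{i\ge1}\gamma_i\alpha_i$. We number the nodes as in Bourbaki.

The element $\gamma=0$ contributes $1$. For $SL_{r+1}$, the element $\varpi_j+\varpi_{r+1-j}$ contributes $t^{2j}(1+t)$ if $2j<r+1$, and $t^{2j}$ if $2j=r+1$. In type $E$, the element $\theta$ contributes
$$(1-t)^3\sum_{m_0\ge2}(2m_0-3)t^{m_0}=t^2-t^4.$$
The other contributions are $t^4+t^5$ from $\varpi_1+\varpi_6$ for $E_6$; $t^4-t^6$ from $\varpi_6$ and $t^6$ from $2\varpi_7$ for $E_7$; and $t^4-t^6$ from $\varpi_1$ for $E_8$.
\end{proof}

\begin{Remark}
The formula can be compared with results obtained by other methods.
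\begin{enumerate}
\item For $G=SL_2$ and $k=4$ there are four paths. They contribute $1$, $t^2$, $3t^2$ and $2t^2+t^3$, with sum $1+6t^2+t^3$. For $k=5$ the twelve paths give $1+21t^2+20t^3+21t^4+t^6$. These are the polynomials $p_4$ and $p_5$ obtained by wallcrossing in \cite{Go}.
\item The polynomial for $SL_{r+1}$ in Corollary~\ref{cubic} agrees, as strange duality predicts, with Yuan's computation for one-dimensional sheaves on plane cubics \cite{Yu}.
\item For $SL_{r+1}$, $E_6$ and $E_7$ the exponents in Corollary~\ref{cubic} are the negatives of the weights of the generators of index one in Wirthm\"uller's theorem on Weyl invariant Jacobi forms \cite{Wi}. The group $E_8$ is the one excluded from that theorem.
\end{enumerate}
\end{Remark}

\end{document}
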